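\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\title[Physical measures for multi-singular hyperbolic flows]
      {Physical measures and stochastic stability for multi-singular hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Theorem}
\newtheorem*{mainc}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
We consider arbitrary $C^{1+\alpha}$ multi-singular hyperbolic vector fields on closed manifolds
of any dimension. With no genericity assumption, we prove that finitely many physical measures
describe Lebesgue almost every orbit, except for orbits converging to a singular chain class
without unstable directions. Bowen's heteroclinic attractor shows that this exception is necessary.
When there are no such classes the vector field is statistically stable and, if it is $C^2$,
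stochastically stable. These are the properties required by the Palis conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Palis \cite{pa} conjectured that a dense set of dynamical systems has finitely many attractors,
that these carry physical measures whose basins have full Lebesgue measure,
and that they are stable under random perturbations.
An early result of this kind is Araujo's dichotomy for $C^1$-generic surface diffeomorphisms \cite{a}.
For flows the first difficulty comes from the singularities.
It is already present for {\em star flows}, those near which all closed orbits remain hyperbolic.
Morales and Pacifico \cite{mp} described the generic star flows in dimension three.
In any dimension, Arbieto, Morales and Santiago \cite{ams} considered $C^1$-generic vector fields
for which no point is a limit of periodic orbits of two different indices.
They showed that a residual set of points is attracted by finitely many sinks
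and sectional-hyperbolic Lyapunov stable sets. This was later refined in \cite{sgw}, \cite{cy}, \cite{pyy}.
The conjecture behind \cite{ams}, that generic star flows are sectional-Axiom A, was disproved by
da Luz \cite{dl}: singularities of different indices can persist in one chain class.
Bonatti and da Luz \cite{bdl} then introduced {\em multi-singular hyperbolicity}
and proved that it holds on a $C^1$ open and dense set of star flows.

The conjecture of Palis concerns Lebesgue measure and not residual sets.
Physical measures were constructed for singular and sectional-hyperbolic attractors in
\cite{appv}, \cite{ley}, \cite{cyz}.
Their finiteness and statistical stability for sectional-hyperbolic attracting sets is proved in \cite{va}.
The work closest to ours is by Crovisier, Wang, Yang and Zhang \cite{cwyz}.
They obtained finitely many physical measures, with basins of full measure,
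for the $C^\infty$ members of a $C^1$ open and dense subset of the multi-singular hyperbolic vector fields,
and also for $C^1$-generic ones.
A result of this form cannot be applied to a given vector field, nor along a given family,
where singular connections do occur.

Here we treat {\em every} multi-singular hyperbolic vector field of class $C^{1+\alpha}$.
We identify the only obstruction to a description by finitely many physical measures.
When it is absent we also prove statistical and stochastic stability.
The chain classes involved need not be isolated, attracting or sectional-hyperbolic.
The precise statement requires some definitions.

Throughout, $M$ is a closed Riemannian manifold of dimension $n\geq 3$
and $X_t$ is the flow of a vector field $X$ on $M$.
A {\em class} is a chain recurrence class.
At a regular point $x$ we write $N_x$ for the orthogonal complement of $X(x)$.
The {\em linear Poincar\'e flow} $\psi_t:N_x\to N_{X_t(x)}$ is $DX_t$ followed by the orthogonal projection.

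Following \cite{clyz}, a compact invariant set $\Lambda$ is {\em multi-singular hyperbolic} if
there are a $\psi_t$-invariant splitting $N=N^s\oplus N^u$ of constant dimensions over its regular points,
constants $\eta_0,T_0>0$ and an isolating neighborhood $V_0$ of its singularities such that:
\begin{itemize}
\item[(a)] $\|\psi_t/N^s_x\|\cdot\|\psi_{-t}/N^u_{X_t(x)}\|<e^{-\eta_0t}$ for $t>T_0$;
\item[(b)] each of these two factors is less than $e^{-\eta_0t}$ if $t>T_0$ and $x,X_t(x)\notin V_0$;
\item[(c)] every singularity $\sigma\in\Lambda$ has an invariant splitting
$T_\sigma M=E^{ss}\oplus E^c\oplus E^{uu}$ with $\dim E^{ss}=\dim N^s$ and $\dim E^{uu}=\dim N^u$.
The eigenvalue $\lambda^c$ of $DX(\sigma)$ on $E^c$ is not zero.
The eigenvalues on $E^{ss}$ have real part less than $-|\lambda^c|$,
and those on $E^{uu}$ have real part greater than $|\lambda^c|$.
At least one of $W^{ss}(\sigma)$, $W^{uu}(\sigma)$ meets $\Lambda$ only at $\sigma$.
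\end{itemize}
We allow $N^s$ or $N^u$ to be zero, as is needed for periodic sinks and sources.
The vector field is {\em multi-singular hyperbolic} if each of its classes is
a hyperbolic singularity or a multi-singular hyperbolic set.

We call a class {\em exceptional} if it contains both a singularity and a regular point, and has $N^u=0$.
The exceptional classes are finite in number, because the singularities are.

The {\em basin} of an invariant probability $\mu$ is the set of points $x$ such that
$\frac1T\int_0^T\delta_{X_t(x)}\,dt\to\mu$ as $T\to\infty$.
We say that $\mu$ is {\em physical} if its basin has positive Lebesgue measure.
An ergodic measure which is not carried by a singularity is {\em hyperbolic} if $\psi_t$ has no zero Lyapunov exponent.
It is {\em SRB} if it has a positive exponent and absolutely continuous conditional measures
on the weak unstable manifolds.

A {\em random perturbation} of $f=X_1$ is a family $(\vartheta_\varepsilon)_{\varepsilon>0}$ of probabilities on
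$\operatorname{Diff}^1(M)$ whose supports converge to $f$ as $\varepsilon\to0$.
We require that, for all $x$, the $\vartheta_\varepsilon$-distribution of $g(x)$ be absolutely continuous
and that its support contain a ball $B(f(x),r_\varepsilon)$, where $r_\varepsilon>0$ does not depend on $x$.
A probability $\nu$ is {\em stationary} if $\nu=\int g_*\nu\,d\vartheta_\varepsilon(g)$.

\begin{main}
Let $X$ be a multi-singular hyperbolic vector field of class $C^{1+\alpha}$, $\alpha>0$.
Then there are finitely many ergodic physical measures $\mu_1,\dots,\mu_l$,
each carried by a sink or else hyperbolic and SRB, with the following property.
\begin{enumerate}
\item For Lebesgue almost every $x\in M$, either $x$ is in the basin of some $\mu_i$ and $\omega(x)=\supp\mu_i$,
or $\omega(x)$ is contained in an exceptional class.
\end{enumerate}
Assume further that $X$ has no exceptional class, and let $\mathcal{P}$ be the convex hull of $\mu_1,\dots,\mu_l$.
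\begin{enumerate}
\setcounter{enumi}{1}
\item {\em (Statistical stability.)} If $Y_j\to X$ in the $C^1$ topology with bounded $C^{1+\alpha}$ norms
and $\nu_j$ is a physical measure of $Y_j$, then every accumulation point of $(\nu_j)$ is in $\mathcal{P}$.
\item {\em (Stochastic stability.)} If $X$ is $C^2$ and $\nu$ is an accumulation point, as $\varepsilon\to0$,
of stationary measures of a random perturbation of $X_1$, then $\int_0^1(X_t)_*\nu\,dt\in\mathcal{P}$.
\end{enumerate}
\end{main}

The second alternative in (1) cannot be removed.
Take Bowen's planar attracting cycle of two saddles, with the contraction stronger than the expansion at each saddle.
Multiply it by a strong normal contraction and complete it with hyperbolic sinks, saddles and sources.
The resulting vector field is multi-singular hyperbolic and the cycle is an exceptional class.
An open set of points then has no time averages \cite{ta}.

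The main step of the proof is Lemma \ref{l5}. It shows that, at any large time,
most of an unstable disc has recently grown to a definite size,
in spite of the cuts made by the singularities.
We discard the points whose passages near a singularity are too long compared with the time that remains,
a rule in the spirit of Benedicks and Carleson \cite{bc}.
The inequalities in (c) leave just the room needed to make the discarded set small.
We also use Liao's scaled sections (see \cite{gy}), the weights of \cite{bdl},
and the arguments with discs of uniform size from \cite{abv}, \cite{bv}.
The proof of (3) follows ideas from \cite{ru}, \cite{coy}, \cite{cce}.

We do not prove the Palis conjecture outside this class of flows,
and we do not claim that the supports of the $\mu_i$ are topological attractors.
For star flows we obtain the following.

\begin{mainc}
There is a $C^1$ open and dense set of star flows in which every $C^2$ vector field has
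finitely many physical measures whose basins cover Lebesgue almost every point,
and is statistically and stochastically stable.
\end{mainc}

\section{Proof}

\noindent
We begin by recording the results we need about multi-singular hyperbolicity.
The first two items are in the introduction of \cite{clyz} (Theorems A, B and C there).
The last one combines the star property, also proved in \cite{clyz}, with a theorem of Liao \cite{li}.

\begin{lemma}
\label{l1}
\begin{enumerate}
\item A multi-singular hyperbolic set has a neighborhood whose maximal invariant set is multi-singular hyperbolic,
with the same dimensions, for $X$ and for all $C^1$ nearby vector fields.
\item A multi-singular hyperbolic class which is not a singularity,
and whose singularities all have the same index, is sectional-hyperbolic for $X$ or for $-X$.
\item A multi-singular hyperbolic vector field is a star flow and has finitely many sinks.
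\end{enumerate}
\end{lemma}

Until the end of Lemma \ref{l7} we fix a class $C$ of $X$ which is not a singularity
and has $u=\dim N^u\geq1$.
The letter $K$ denotes positive constants depending only on $X$ and $C$. It may change from line to line.

Call a singularity $\sigma\in C$ {\em contracting} if $\lambda^c<0$ and {\em expanding} if $\lambda^c>0$.
Both $W^s(\sigma)$ and $W^u(\sigma)$ contain regular points of $C$.
Hence (c) gives $W^{ss}(\sigma)\cap C=\{\sigma\}$ in the contracting case
and $W^{uu}(\sigma)\cap C=\{\sigma\}$ in the expanding case.
Put $E_\sigma=E^c\oplus E^{uu}$ in the former case and $E_\sigma=E^{ss}\oplus E^c$ in the latter.
In the projective tangent bundle, let $\hat C$ consist of the lines $\mathbb{R}X(x)$, for regular $x\in C$,
and of all lines contained in the spaces $E_\sigma$.

\begin{lemma}
\label{l2}
The set $\hat C$ is compact.
Given neighborhoods $\mathcal{N}$ of $\hat C$ and $V'$ of the singularities of $C$,
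there is a neighborhood $U$ of $C$ with the following property.
If $x\notin V'$ has its forward orbit in $U$, then $\mathbb{R}X(X_t(x))\in\mathcal{N}$ for all $t\geq0$.
\end{lemma}

\begin{proof}
Let $y_j$ be either regular points of $C$, or points on forward orbits which start outside $V'$
and stay within $1/j$ of $C$.
Assume that $y_j\to y$ and $\mathbb{R}X(y_j)\to L$. Both assertions follow if we show that $L\in\hat C$.
This is clear if $y$ is regular.

Suppose that $y=\sigma$ is contracting and $L\not\subset E_\sigma$.
Then the backward iterates of $L$ approach $E^{ss}$.
On a small ball $B\subset V'$ about $\sigma$ there is a backward invariant cone field around $E^{ss}$
whose vectors grow backwards at a rate greater than $|\lambda^c|$.
For large $j$, the vector $X$ enters this cone after a fixed time along the backward orbit of $y_j$.
So this orbit leaves $B$, at a point $z_j$, after a time tending to infinity.
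A limit $z\in\partial B$ of the $z_j$ belongs to $C$.
Its forward orbit stays in $B$, and $\|X(X_t(z))\|$ decays at a rate greater than $|\lambda^c|$.
Thus $z\in W^{ss}(\sigma)\cap C$, which is impossible.
The expanding case is the same, with the forward orbit of $y_j$.
\end{proof}

Choose a positive continuous function $w$ on the set of regular points,
equal to $\|X\|$ near the contracting singularities of $C$ and to $1$ near the expanding ones.

\begin{lemma}
\label{l3}
After multiplying $X$ by a large constant, there are a neighborhood $\mathcal{N}$ of $\hat C$,
a continuous field $\mathcal{C}$ of narrow closed cones around $N^u$ over $\mathcal{N}$, a number $\eta>0$,
small balls $V_\sigma$ about the singularities of $C$ and numbers $0\leq a_\sigma<b_\sigma$ as follows.
Suppose that the flow directions at $x$ and $X_1(x)$ are in $\mathcal{N}$, and put
$$
m(x)=\min\{\|\psi_1(v)\|:v\in\mathcal{C}(x),\ \|v\|=1\}.
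$$
\begin{itemize}
\item[(i)] $\psi_1$ sends $\mathcal{C}(x)$ into the interior of $\mathcal{C}(X_1(x))$,
and contracts the distance between $u$-planes in the cone by at least one half.
\item[(ii)] $m(x)\geq e^{\eta}\,w(x)/w(X_1(x))$.
\item[(iii)] Let $x\in V_\sigma$. If $\sigma$ is contracting, then $m(x)\geq e^{-a_\sigma}$ and
$\|X(X_1(x))\|\geq e^{-a_\sigma}\|X(x)\|$.
If $\sigma$ is expanding, then $a_\sigma=0$ and $m(x)\geq\|X(X_1(x))\|/\|X(x)\|$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(iv)] if $X_j(y)\in V_\sigma$ for $1\leq j\leq\tau$, then $\dist(y,W^s_{loc}(\sigma))\leq Ke^{-b_\sigma\tau}$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $\psi_t$ to the projective bundle as the action of $DX_t$ on $T_xM/L\simeq L^\perp$ (see \cite{lgw}).
By (a), it is dominated over the closure of the regular lines of $\hat C$.
Over the lines $L\subset E_\sigma$ it has the dominated splitting
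$$
(E^{ss}+L)/L\ \oplus\ E_\sigma/L
\quad\mbox{ or }\quad
E_\sigma/L\ \oplus\ (E^{uu}+L)/L,
$$
according to whether $\sigma$ is contracting or expanding.
The dimensions agree. By uniqueness these splittings form one dominated splitting $N^s\oplus N^u$ over $\hat C$.

The cocycle $(w(X_t(x))/w(x))\,\psi_t$ extends continuously to $\hat C$.
We claim that its exponents on $N^u$ are positive for every ergodic measure.
Over a contracting singularity the cocycle measures the area of $2$-planes in $E_\sigma$, which grows by (c).
Over an expanding singularity it is conjugate to $DX_t/E^{uu}$.
For any other ergodic measure, almost every orbit returns infinitely often to a compact set
of regular points outside $V_0$, and (b) applies.
This proves the claim. By compactness the cocycle expands $N^u$ uniformly.
So (i) and (ii) hold for a large time, a narrow cone and a small $\mathcal{N}$. We take this time as the unit.

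For a contracting $\sigma$, choose $a_\sigma<b_\sigma$ strictly between $|\lambda^c|$
and the least real part of the eigenvalues on $E^{uu}$.
The minimal norm of the map induced on $E_\sigma/L$ is at least that of $DX_1/E_\sigma$.
This gives (iii), provided that the time unit is large and $V_\sigma$ and $\mathcal{N}$ are small.
For an expanding $\sigma$, choose $0<b_\sigma<\lambda^c$. Then (iii) is the domination between $E_\sigma$ and $E^{uu}$.
In both cases $b_\sigma$ is less than all the expansion rates at $\sigma$, which gives (iv).
\end{proof}

Since $a_\sigma<b_\sigma$, we can fix positive numbers $q_\sigma$, $\theta<1$ and $c$ such that,
with $q=\max q_\sigma$,
\begin{equation}
\label{e1}
a_\sigma q_\sigma\leq1-\theta,\qquad b_\sigma q_\sigma\geq1+\theta,\qquad 2c\leq\eta,\qquad 4cq\leq\theta.
\end{equation}
If $C$ has no singularities we take $q=1$.
Let $V$ be the union of the balls $V_\sigma$, and let $V'$ be the union of the concentric open balls of half the radius.
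Fix a compact neighborhood $U$ of $C$ as in Lemmas \ref{l1}(1) and \ref{l2}, containing no further singularities.
Consider the compact set
$$
\Gamma=\{x\in U\setminus V':X_t(x)\in U\mbox{ for all }t\geq0\}.
$$
For $x\in\Gamma$ we write $x_j=X_j(x)$ and $m(i,j)=m(x_i)\cdots m(x_{j-1})$.

At a regular point $x$, take as normal section the image under $\exp_x$ of a ball in $N_x$
whose radius is a fixed small multiple of $\|X(x)\|$.
We {\em scale} it by dividing lengths by $\|X(x)\|$.
This dilation turns $X$ into a vector field of unit speed at the origin, with uniform $C^{1+\alpha}$ bounds.
Consequently the holonomies from the section at $x$ to the section at $X_1(x)$, and their flight times,
are defined on scaled balls of uniform radius and are uniformly $C^{1+\alpha}$ there.

Given $\delta,\beta,H>0$, a {\em $u$-disc of radius $r\leq\delta\|X(x)\|$ at $x$}
is a $u$-dimensional disc in the section at $x$ such that:
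it is its own intrinsic ball of radius $r$ about $x$; it is tangent to $\mathcal{C}(x)$;
and its tangent planes are $\beta$-H\"older with constant $H$ in the scaled section.
We use the same name for the smaller intrinsic balls of such a disc.
After sliding along the flow to the section at its center, such a ball satisfies the same conditions
with slightly worse constants, and one iterate restores the constants.
We write $|A|$ for the volume of a subset $A$ of a $u$-disc,
and $D'$ for the ball concentric with $D$ of half the radius.

\begin{lemma}
\label{l4}
The constants $\delta,\beta,H$ can be chosen so that the following holds.
Let $D$ be a $u$-disc of radius $r$ and let $x\in D'\cap\Gamma$.
Suppose that $s\in\mathbb{N}$ and $\rho>0$ satisfy
\begin{equation}
\label{e2}
\rho e^{c(s-j)}\leq\delta\|X(x_j)\|\,m(j,s)\quad(0\leq j\leq s),
\qquad
\rho e^{cs}\leq m(0,s)\,r/4.
\end{equation}
Then the holonomy along $x_0,\dots,x_s$ maps a neighborhood $D(x,s,\rho)\subset D$ of $x$ onto a $u$-disc of radius $\rho$ at $x_s$.
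The image at time $j$ has scaled diameter at most $K\delta e^{-c(s-j)/2}$.
The flight time differs from $s$ by less than $1/2$, and the Jacobian varies by a factor of at most $K$.

If $x$ and $y$ both satisfy \eqref{e2} and the sets $D(x,s,\rho/10)$ and $D(y,s,\rho/10)$ meet,
then $y\in D(x,s,\rho/2)$.
\end{lemma}

\begin{proof}
This is the argument for hyperbolic times in \cite{abv}, carried out in the scaled sections.
On the scaled $\delta$-ball, the derivative of a one-step holonomy is within $K\delta^\alpha$ of its value at the center.
So, for small $\delta$, the holonomy preserves the cones and multiplies the unscaled length of their vectors
by at least $e^{-c/2}m(x_j)$.
By Lemma \ref{l3}(i) it replaces a H\"older constant $H$ by at most $\frac23K^\beta H+K$.
This is less than $\frac45H$ when $\beta\leq\alpha$ is small and $H$ is large.

Put $r_j=\rho e^{c(s-j)/2}/m(j,s)$.
Then $r_{j+1}=e^{-c/2}m(x_j)r_j$ and $r_s=\rho$.
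By \eqref{e2}, $r_0\leq r/4$ and $r_j\leq\delta\|X(x_j)\|e^{-c(s-j)/2}$.
By induction, the image of a $u$-disc of radius $r_j$ at $x_j$ contains one of radius $r_{j+1}$ at $x_{j+1}$.
This defines $D(x,s,\rho)$ and bounds the diameters.
The scaled diameters decay geometrically in $s-j$.
Summing over $j$ bounds the distortion by $K$ and the deviation of the flight time by $K\delta$.

Finally, if the two sets in the last assertion meet, then the two holonomies differ by a sliding along the flow of time at most $K\delta$.
Such a sliding is nearly an isometry, and the assertion follows.
\end{proof}

We now come to the main estimate.

\begin{lemma}
\label{l5}
For every $\varepsilon>0$ there are $\rho>0$ and $T\in\mathbb{N}$ with the following property.
For every $u$-disc $D$ and every sufficiently large integer $t$,
there are finite sets $F_s\subset D'\cap\Gamma$, for $t-T\leq s\leq t$, such that:
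\begin{enumerate}
\item if $x\in F_s$, then $x_s\notin V$ and $D(x,s,10\rho)$ is defined;
\item for each $s$, the sets $D(x,s,\rho)$ with $x\in F_s$ are pairwise disjoint;
\item the sets $D(x,s,5\rho)$, with $t-T\leq s\leq t$ and $x\in F_s$,
cover $D'\cap\Gamma$ up to a set of volume at most $\varepsilon|D|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in D'\cap\Gamma$. Call a time $j$ {\em free} if $j=0$ or $x_j\notin V$.
A {\em passage} starts at a free time $s_0$ if $x_{s_0+1}$ lies in some $V_\sigma$.
Its {\em length} $\tau\in\mathbb{N}\cup\{\infty\}$ is the number of consecutive iterates that follow in $V_\sigma$.
When $\tau$ is finite, $s_1=s_0+\tau+1$ is the next free time.

At free times $\|X\|$ and $w$ are bounded away from $0$ and $\infty$. So Lemma \ref{l3}(ii) gives
\begin{equation}
\label{e3}
m(i,j)\geq K^{-1}e^{\eta(j-i)}\quad\mbox{ for free times }i\leq j.
\end{equation}
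Within a passage we have
\begin{equation}
\label{e4}
\|X(x_j)\|\,m(j,s_1)\geq K^{-1}e^{-a_\sigma\tau}\quad\mbox{ for }s_0<j<s_1.
\end{equation}
Indeed, if $\sigma$ is contracting, Lemma \ref{l3}(iii) gives $\|X(x_j)\|\geq K^{-1}e^{-a_\sigma(j-s_0)}$
and $m(j,s_1)\geq e^{-a_\sigma(s_1-j)}$.
If $\sigma$ is expanding, it gives $\|X(x_j)\|\,m(j,s_1)\geq\|X(x_{s_1})\|$.

Fix a small $\rho_*>0$, independent of $D$ and $t$, and put
$$
\rho_s=\rho_*e^{-c(t-s)},\qquad 0\leq s\leq t.
$$
A passage near $\sigma$ starting at $s_0<t$ is {\em too long} if $\tau>q_\sigma\log(1/\rho_{s_0})$.

\medskip
{\em Step 1. If $s\leq t$ is free and no passage starting before $s$ is too long,
then \eqref{e2} holds with $\rho_s$ in place of $\rho$.}

For a free $j$, the first inequality in \eqref{e2} follows from \eqref{e3} when $\rho_*$ is small.
Let now $j$ lie in a passage, so that $s_0<j<s_1\leq s$.
By \eqref{e1}, \eqref{e3} and \eqref{e4},
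$$
\|X(x_j)\|\,m(j,s)\geq K^{-1}\rho_{s_0}^{1-\theta}e^{\eta(s-s_1)}.
$$
On the other hand, \eqref{e1} also gives
$$
\rho_se^{c(s-j)}\leq\rho_{s_0}e^{2c(\tau+1)}e^{2c(s-s_1)}\leq K\rho_{s_0}^{1-\theta/2}e^{\eta(s-s_1)}.
$$
The second quantity divided by the first is at most $K\rho_*^{\theta/2}$, which is less than $\delta$ for small $\rho_*$.
Finally,
$$
\rho_se^{cs}=\rho_0e^{2cs}\leq K\rho_*e^{-ct}m(0,s).
$$
This gives the second inequality in \eqref{e2} when $t$ is large.

\medskip
{\em Step 2. The set $B_s$ of points whose first too long passage starts at $s$
has volume at most $K\rho_s^{\theta u}|D|$.}

Let $z\in\Gamma\cap W^s_{loc}(\sigma)$. No nonzero vector of $\mathcal{C}(z)$ is tangent to $W^s(\sigma)$.
Indeed, tangent vectors tend to zero under $DX_j$,
while vectors of the cone tend to infinity under $\psi_j$, by Lemma \ref{l3}(ii) and because $w$ is bounded on $U$.
By compactness the angle between the cone and $W^s_{loc}(\sigma)$ is bounded below,
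and this remains true near $\Gamma\cap W^s_{loc}(\sigma)$.

Let $x\in B_s$. Then $x_s\in\Gamma$, and by Lemma \ref{l3}(iv) and \eqref{e1},
$$
\dist(x_s,W^s_{loc}(\sigma))\leq K\rho_s^{1+\theta}.
$$
So the bound on the angle applies near $x_s$ if $\rho_*$ is small.
By Step 1 the set $D(x,s,\rho_s)$ is defined.
The holonomy sends $B_s\cap D(x,s,\rho_s/2)$ to points of a $u$-disc
which lie within $K\rho_s^{1+\theta}$ of $W^s_{loc}(\sigma)$.
By the bound on the angle, these points form a set of diameter at most $K\rho_s^{1+\theta}$.
The distortion bound now gives
$$
|B_s\cap D(x,s,\rho_s/2)|\leq K\rho_s^{\theta u}\,|D(x,s,\rho_s/10)|.
$$
Take a maximal disjoint family of sets $D(x,s,\rho_s/10)$ with $x\in B_s$.
By Lemma \ref{l4} the corresponding sets $D(x,s,\rho_s/2)$ cover $B_s$.
Summing the last inequality over this family proves Step 2.

\medskip
{\em Step 3. Conclusion.}
By Step 2, the points having a too long passage have total volume at most $K\rho_*^{\theta u}|D|$.
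We choose $\rho_*$ so that this is at most $\varepsilon|D|$.
Let $x$ be any other point of $D'\cap\Gamma$ and let $s\leq t$ be its last free time.
If $s<t$, a passage of length at least $t-s$ starts at $s$. Hence
$$
t-s\leq q\log(1/\rho_s)=q\log(1/\rho_*)+qc(t-s).
$$
Since $qc<1/2$, we get $t-s\leq T$, where $T=\lceil2q\log(1/\rho_*)\rceil$.
For large $t$ we have $s>0$, so $x_s\notin V$.
Put $\rho=\rho_*e^{-cT}/10$. By Step 1 the set $D(x,s,10\rho)$ is defined.
For each $s$, choose $F_s$ maximal among the sets of such points for which (2) holds.
The last assertion of Lemma \ref{l4} gives (3).
\end{proof}

Lemmas \ref{l2} to \ref{l5} also hold, with the same $U$, $V$ and constants,
for all vector fields $C^1$ close to $X$ with a given bound on the $C^{1+\alpha}$ norm.
The inequalities in Lemma \ref{l3} persist by continuity.
In the two compactness arguments (Lemma \ref{l2} and the bound on the angle in Step 2)
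one lets the vector field vary along with the point.

Fix $\varepsilon_0$ so small that $\varepsilon_0|D|\leq|D'|/4$ for all $u$-discs $D$.
Let $\bar\rho$ and $\bar T$ be the constants given by Lemma \ref{l5} for $\varepsilon_0$.
The volumes of $D(x,s,5\bar\rho)$ and $D(x,s,\bar\rho)$ are comparable.
So there is $\gamma>0$ with the following property:
\begin{itemize}
\item[$(*)$] if $|D'\cap\Gamma|\geq|D'|/2$ and $t$ is large, then for some $s\in[t-\bar T,t]$
the disjoint sets $D(x,s,\bar\rho)$, $x\in F_s$, have total volume at least $\gamma|D|$.
\end{itemize}
Let $\mathcal{D}$ be the set of $u$-discs of radius $\bar\rho$ whose center lies in $\Gamma\setminus V$
and all of whose points lie in $\Gamma$.
The H\"older bound makes $\mathcal{D}$ compact in the $C^1$ topology.
For an invariant probability $\mu$, let $B(\mu)$ be the set of points $x$ in the basin of $\mu$ with $\omega(x)=\supp\mu$.
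This set is invariant by the flow.

\begin{lemma}
\label{l6}
For every $\Delta\in\mathcal{D}$ there are a hyperbolic SRB physical measure $\mu$ and a number $\kappa>0$
such that $|\tilde\Delta\cap B(\mu)|\geq\kappa$ for every $u$-disc $\tilde\Delta$ that is $C^1$ close to $\Delta$.
\end{lemma}

\begin{proof}
For a $u$-disc $\Sigma$, let $\ell_\Sigma$ be its normalized volume and put
$\hat\ell_\Sigma=\int_{-1/2}^{1/2}(X_r)_*\ell_\Sigma\,dr$.
Apply $(*)$ to $\Delta$ for the large multiples $t$ of $\bar T+3$.
The image $\Sigma$ of each set $D(x,s,\bar\rho)$ belongs to $\mathcal{D}$.
By Lemma \ref{l4},
$$
\int_{s-1}^{s+1}(X_r)_*\big(\ell_\Delta|_{D(x,s,\bar\rho)}\big)\,dr\ \geq\ K^{-1}\,\ell_\Delta(D(x,s,\bar\rho))\ \hat\ell_\Sigma.
$$
Sum these inequalities and pass to a limit of the averages $\frac1R\int_0^R(X_r)_*\ell_\Delta\,dr$.
We obtain an invariant probability $\bar\mu$ supported in $U$, and a nonzero measure $P$ on $\mathcal{D}$, such that
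\begin{equation}
\label{e5}
\bar\mu\ \geq\ \int\hat\ell_\Sigma\,dP(\Sigma).
\end{equation}
Every $\Sigma\in\supp P$ is a limit of images of subdiscs of $\Delta$ at times tending to infinity.
By the diameter bound in Lemma \ref{l4}, any two points of $\Sigma$ are exponentially backward asymptotic, up to a time shift.

For $\bar\mu$-almost every $y$, the forward and backward time averages converge to one ergodic measure $\mu_y$,
the point $y$ lies in $\supp\mu_y\cap B(\mu_y)$, and it is regular in the sense of Pesin theory.
By \eqref{e5}, the same is true of almost every point of $P$-almost every $\Sigma$.
Backward averages agree on $\Sigma$, so there $\mu_y$ is a single measure $\mu_\Sigma$.
It is not carried by a singularity, because $y\in\supp\mu_y$.
By Lemma \ref{l1}(1), property (b) and recurrence, it is hyperbolic with $n-1-u$ negative exponents.

The vectors of the cone have positive exponents.
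So the stable manifolds of these points $y$ are transverse to the $(u+1)$-dimensional disc $X_{[-1/2,1/2]}(\Sigma)$.
These manifolds are contained in $B(\mu_\Sigma)$.
Choose a subset of positive volume in the interior of this disc on which the Pesin constants are uniform.
The stable holonomy from it to any $C^1$ nearby disc is absolutely continuous, with bounded Jacobian \cite{bp}.
Hence every $u$-disc close to $\Sigma$ meets $B(\mu_\Sigma)$ in a set whose volume is bounded below.
By Fubini's theorem $\mu_\Sigma$ is physical.

There are at most countably many physical measures.
So one of them, $\mu$, equals $\mu_\Sigma$ for a set of discs of positive $P$-measure.
The part of the integral in \eqref{e5} coming from these discs is absolutely continuous with respect to $\mu$.
It is a superposition of volumes on pieces of weak unstable manifolds.
Thus the conditional measures of $\mu$ on these manifolds have a nonzero absolutely continuous part.
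That part is invariant, so by ergodicity $\mu$ is SRB.

Take one of these discs $\Sigma$ in $\supp P$.
Some subdisc of the interior of $\Delta$ has an image as close to $\Sigma$ as we wish.
By continuity of this finite-time holonomy, the same is true of every $\tilde\Delta$ close to $\Delta$. The lemma follows.
\end{proof}

\begin{lemma}
\label{l7}
There are finitely many hyperbolic SRB physical measures $\mu_i$ such that $B=\bigcup_iB(\mu_i)$ contains
almost every point of $D\cap\Gamma$, for every $u$-disc $D$.
Moreover, $B$ contains Lebesgue almost every point whose forward orbit stays in $U$.
\end{lemma}

\begin{proof}
By Lemma \ref{l6} and the compactness of $\mathcal{D}$, we can choose finitely many measures and $\kappa>0$
such that every $u$-disc in a neighborhood of $\mathcal{D}$ meets $B$ in a set of volume at least $\kappa$.
If $\mathcal{D}$ is empty we choose no measure.

Suppose that $A=(D\cap\Gamma)\setminus B$ has positive volume.
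Around a density point of $A$ there are subdiscs $D_j$ with $|D_j\setminus A|\leq|D_j|/j$.
By $(*)$, one of the sets $D_j(x,s,\bar\rho)$ has a proportion at most $1/(\gamma j)$ outside $A$.
Its image $\Sigma_j$ is a $u$-disc of radius $\bar\rho$ centered in $\Gamma\setminus V$.
Apart from a proportion $K/(\gamma j)$, the points of $\Sigma_j$ lie in $\Gamma\setminus B$.
Since $\Gamma$ is closed, every limit of the $\Sigma_j$ belongs to $\mathcal{D}$.
But $|\Sigma_j\cap B|\to0$, which contradicts the choice of $\kappa$. This proves the first assertion.

A forward orbit contained in $U$ either converges to a singularity of $C$ or meets $\Gamma$.
The singularities of $C$ are saddles, so the first case concerns a null set.
Near each point of $\Gamma$, foliate $M$ by flat discs parallel to $N^u$.
Fubini's theorem and the first assertion show that $\Gamma\setminus B$ is null. The second assertion follows.
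\end{proof}

For random perturbations we need the following form of the entropy estimates in \cite{coy}, \cite{cce}.

\begin{lemma}
\label{l8}
Let $Q$ be a compact invariant set of $f=X_1$ with a dominated splitting $E\oplus F$, where $F$ is the more expanded bundle.
Let $\nu_j$ be ergodic stationary measures for $\vartheta_{\varepsilon_j}$, with $\varepsilon_j\to0$.
If $\nu_j\to\nu$ and the supports accumulate only on $Q$, then
$$
h_\nu(f)\geq\int\log|\det Df/F|\,d\nu.
$$
\end{lemma}

\begin{proof}
Use an adapted metric \cite{go}, and extend $F$ and $\varphi=\log|\det Df/F|$ continuously near $Q$.
Given $\kappa>0$, there are a narrow cone field around $F$ and $\rho>0$ such that the following holds near $Q$,
for large $j$ and all $g\in\supp\vartheta_{\varepsilon_j}$.
The map $g$ sends vectors of the cone, and chords of length less than $\rho$ lying in the cone, into the cone.
Its Jacobian on $\dim F$-planes of the cone at $x$ is at least $e^{\varphi(x)-\kappa}$.

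Take a finite partition $\xi$ of diameter less than $\rho$ whose boundary is $\nu$-null.
For $\omega=(g_1,g_2,\dots)$ put
$$
\xi^k_\omega=\bigvee_{i<k}(g_i\circ\cdots\circ g_1)^{-1}\xi,
\qquad
h_j=\inf_k\frac1k\int H_{\nu_j}(\xi^k_\omega)\,d\vartheta_{\varepsilon_j}^{\mathbb{N}}(\omega).
$$
The measure $\nu_j$ is absolutely continuous.
Apply the Shannon--McMillan--Breiman theorem for random maps \cite{bo}, together with the theorems of Birkhoff and Fubini.
We find $\omega$, a small disc $D$ of dimension $\dim F$ tangent to the cone, and $A\subset D$ of positive volume such that,
for all large $k$:
\begin{itemize}
\item $A$ meets at most $e^{k(h_j+\kappa)}$ elements of $\xi^k_\omega$;
\item along the orbit of every point of $A$, the sum of $\varphi$ over $k$ iterates is at least $k(\int\varphi\,d\nu_j-\kappa)$.
\end{itemize}
Intersect $A$ with one element of $\xi^k_\omega$.
The image of this set at time $k-1$ has diameter less than $\rho$ and all its chords in the cone.
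So the image has volume bounded independently of $k$.
The set itself therefore has volume at most a constant times $\exp(-k(\int\varphi\,d\nu_j-2\kappa))$.
Since $A$ has positive volume, $h_j\geq\int\varphi\,d\nu_j-3\kappa$.

For each fixed $k$ we have $\limsup_jh_j\leq\frac1kH_\nu(\bigvee_{i<k}f^{-i}\xi)$.
Hence $h_\nu(f)\geq\int\varphi\,d\nu-3\kappa$, and $\kappa$ is arbitrary.
\end{proof}

\begin{proof}[Proof of the Theorem]
We attach a neighborhood $U_C$ to each class $C$.
If $C$ is a singularity, we take an isolating neighborhood.
Otherwise, if $N^u=0$ we take the neighborhood in Lemma \ref{l1}(1), and if $N^u\neq0$ the one in Lemma \ref{l7}.
Classes vary upper semicontinuously and the chain recurrent set is compact.
So there are finitely many of these neighborhoods such that every class lies in the interior of one of them.
Every forward orbit eventually stays in one of them.

In a neighborhood of the first kind such an orbit converges to the singularity.
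These orbits form a null set unless the singularity is a sink.
In a neighborhood of the second kind, every class other than a singularity has $N^u=0$.
It is therefore a periodic sink or an exceptional class.
For a neighborhood of the third kind we apply Lemma \ref{l7}.
There are finitely many sinks by Lemma \ref{l1}(3). This proves (1).

From now on $X$ has no exceptional class. By (1), $\mu_1,\dots,\mu_l$ are all its physical measures.

We prove (2). Suppose that $\nu_j\to\nu$.
The points in the basin of $\nu_j$ converge to the class of $Y_j$ containing $\supp\nu_j$.
Along a subsequence these classes accumulate inside one class $C$ of $X$.
If $C$ is a singularity or a periodic sink, they are its continuations.
Then $C$ is a sink and $\nu$ is the measure it carries.

Otherwise $N^u\neq0$ on $C$, and we use Lemma \ref{l5} for $Y_j$, with an arbitrary $\varepsilon>0$.
By Fubini's theorem and the density theorem, there is a $u$-disc $D$ for $Y_j$
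such that the set $A$ of points of $D'\cap\Gamma$ in the basin of $\nu_j$ has volume at least $|D'|/2$.
Then $\nu_j$ is the limit of the time averages of the normalized volume on $A$.
Consider the average over a time interval $[t,t+1]$, with $t$ large.
The points not covered in Lemma \ref{l5}(3) contribute mass at most $K\varepsilon$.
By Lemma \ref{l4}, the rest is bounded above by a combination of measures
$$
\int_{-1}^{T+2}((Y_j)_r)_*\ell_\Sigma\,dr,
$$
where the $\Sigma$ are $u$-discs of radius $5\rho$ centered outside $V$.
The sum of the coefficients is at most $K(T+1)$, by Lemma \ref{l5}(2).
Now average over $t$, and let first $t$ and then $j$ tend to infinity. We obtain
$$
\nu\ \leq\ \nu'+\int\!\!\int_{-1}^{T+2}(X_r)_*\ell_\Sigma\,dr\,dP(\Sigma),
$$
where $\nu'$ has mass at most $K\varepsilon$ and $P$ is a finite measure on the $u$-discs of $X$.
The measure $\nu$ is carried by $C$.
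By Lemma \ref{l7}, the double integral gives measure zero to $C\setminus\bigcup_iB(\mu_i)$.
So $\nu$ gives mass at least $1-K\varepsilon$ to the union of the basins.
As $\varepsilon$ is arbitrary, this mass is $1$, and Birkhoff's theorem gives $\nu\in\mathcal{P}$.

We prove (3). Since $\mathcal{P}$ is compact and convex, it is enough to consider
a limit $\nu$ of ergodic stationary measures $\nu_j$.
Recall that the flow and its time-one map $f$ have the same classes \cite{hu}.
By (1), every Lyapunov stable class contains the support of some $\mu_i$. So there are finitely many such classes.

The set $\supp\nu_j$ contains a ball of fixed radius around $f(x)$ for each of its points $x$.
Thus it is a trapping region, and it contains a Lyapunov stable class $Q$.
We may assume that $Q$ does not depend on $j$.
A typical random orbit is recurrent and dense in $\supp\nu_j$.
So every Hausdorff limit of these supports is chain transitive, and therefore equal to $Q$.
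If $Q$ is a sink, we are done.

Otherwise $N^u\neq0$ on $Q$.
A Lyapunov stable set contains the unstable manifolds of its singularities.
So $Q$ has no expanding singularity, since for these $W^{uu}(\sigma)\cap Q=\{\sigma\}$.
By Lemma \ref{l1}(2), and because its singularities are contracting, $Q$ is sectional-hyperbolic for $X$.
That is, $T_QM=E\oplus F$ is dominated, $E$ is contracted, $\dim F\geq2$, and the area of $2$-planes in $F$ is expanded.
Put $\varphi=\log|\det Df/F|$ and $\bar\nu=\int_0^1(X_t)_*\nu\,dt$.
The measures $\nu$ and $\bar\nu$ have the same entropy and give the same integral to $\varphi$.
So Lemma \ref{l8} yields
$$
h_{\bar\nu}(f)\geq\int\varphi\,d\bar\nu.
$$

Consider the ergodic components $\mu$ of $\bar\nu$ for the flow.
If $\mu$ is carried by a singularity, then $h_\mu(f)=0<\int\varphi\,d\mu$.
If not, $\int\varphi\,d\mu$ is the sum of its positive exponents, and $h_\mu(f)\leq\int\varphi\,d\mu$ by Ruelle's inequality.
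Hence almost every component is of the second kind and satisfies Pesin's entropy formula.
Such a component is SRB by \cite{ly}. Being hyperbolic, it is physical, by the absolute continuity of the stable holonomy
(see \cite{ps} or the proof of Lemma \ref{l6}).
So it is one of the $\mu_i$, and $\bar\nu\in\mathcal{P}$.
\end{proof}

\begin{proof}[Proof of the Corollary]
By \cite{bdl}, \cite{clyz}, the multi-singular hyperbolic vector fields are open and dense among the star flows.
Among them, having no exceptional class is an open property,
by Lemma \ref{l1}(1) and the upper semicontinuity of the classes.
It is also dense. Indeed, for a $C^1$-generic vector field,
every class which is not a singularity is a Hausdorff limit of periodic orbits \cite{cr}, \cite{gy}.
By Lemma \ref{l1}(1), the periodic orbits close to an exceptional class are sinks.
An exceptional class would thus be a limit of infinitely many sinks, contrary to Lemma \ref{l1}(3).
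The Theorem applies to every $C^2$ vector field in the resulting open and dense set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abv} J. F. Alves, C. Bonatti, M. Viana,
SRB measures for partially hyperbolic systems whose central direction is mostly expanding,
{\em Invent. Math.} 140 (2000).

\bibitem{a} A. Araujo,
{\em Exist\^encia de atratores hiperb\'olicos para difeomorfismos de superf\'icies}, Thesis, IMPA, 1987.

\bibitem{va} V. Araujo,
Finitely many physical measures for sectional-hyperbolic attracting sets and statistical stability,
{\em Ergodic Theory Dynam. Systems} 41 (2021).

\bibitem{appv} V. Araujo, M. J. Pacifico, E. R. Pujals, M. Viana,
Singular-hyperbolic attractors are chaotic, {\em Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{ams} A. Arbieto, C. A. Morales, B. Santiago,
Lyapunov stability and sectional-hyperbolicity for higher-dimensional flows, {\em Math. Ann.} 361 (2015).

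\bibitem{bp} L. Barreira, Ya. Pesin, {\em Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{bc} M. Benedicks, L. Carleson,
On iterations of $1-ax^2$ on $(-1,1)$, {\em Ann. of Math.} 122 (1985).

\bibitem{bo} T. Bogensch\"utz,
Entropy, pressure, and a variational principle for random dynamical systems,
{\em Random Comput. Dynam.} 1 (1992/93).

\bibitem{bdl} C. Bonatti, A. da Luz,
Star flows and multisingular hyperbolicity, {\em J. Eur. Math. Soc.} 23 (2021).

\bibitem{bv} C. Bonatti, M. Viana,
SRB measures for partially hyperbolic systems whose central direction is mostly contracting,
{\em Israel J. Math.} 115 (2000).

\bibitem{cce} E. Catsigeras, M. Cerminara, H. Enrich,
The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting,
{\em Ergodic Theory Dynam. Systems} 35 (2015).

\bibitem{coy} W. Cowieson, L.-S. Young,
SRB measures as zero-noise limits, {\em Ergodic Theory Dynam. Systems} 25 (2005).

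\bibitem{cr} S. Crovisier,
Periodic orbits and chain-transitive sets of $C^1$-diffeomorphisms,
{\em Publ. Math. Inst. Hautes \'Etudes Sci.} 104 (2006).

\bibitem{clyz} S. Crovisier, A. da Luz, D. Yang, J. Zhang,
On the notions of singular domination and (multi-)singular hyperbolicity,
{\em Sci. China Math.} 63 (2020); arXiv:2003.07099.

\bibitem{cwyz} S. Crovisier, X. Wang, D. Yang, J. Zhang,
On physical measures of multi-singular hyperbolic vector fields, {\em Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{cy} S. Crovisier, D. Yang,
Robust transitivity of singular hyperbolic attractors, {\em Math. Z.} 298 (2021).

\bibitem{cyz} S. Crovisier, D. Yang, J. Zhang,
Empirical measures of partially hyperbolic attractors, {\em Comm. Math. Phys.} 375 (2020).

\bibitem{dl} A. da Luz, Star flows with singularities of different indices, arXiv:1806.09011.

\bibitem{gy} S. Gan, D. Yang,
Morse--Smale systems and horseshoes for three dimensional singular flows,
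{\em Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{go} N. Gourmelon,
Adapted metrics for dominated splittings, {\em Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem{hu} M. Hurley,
Chain recurrence, semiflows, and gradients, {\em J. Dynam. Differential Equations} 7 (1995).

\bibitem{ly} F. Ledrappier, L.-S. Young,
The metric entropy of diffeomorphisms I, {\em Ann. of Math.} 122 (1985).

\bibitem{ley} R. Leplaideur, D. Yang,
SRB measures for higher dimensional singular partially hyperbolic attractors,
{\em Ann. Inst. Fourier} 67 (2017).

\bibitem{lgw} M. Li, S. Gan, L. Wen,
Robustly transitive singular sets via approach of an extended linear Poincar\'e flow,
{\em Discrete Contin. Dyn. Syst.} 13 (2005).

\bibitem{li} S. Liao, Obstruction sets II, {\em Acta Sci. Natur. Univ. Pekinensis} 2 (1981).

\bibitem{mp} C. A. Morales, M. J. Pacifico,
A dichotomy for three-dimensional vector fields, {\em Ergodic Theory Dynam. Systems} 23 (2003).

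\bibitem{pyy} M. J. Pacifico, F. Yang, J. Yang,
An entropy dichotomy for singular star flows, arXiv:2101.09480.

\bibitem{pa} J. Palis,
A global view of dynamics and a conjecture on the denseness of finitude of attractors,
{\em Ast\'erisque} 261 (2000).

\bibitem{ps} C. Pugh, M. Shub, Ergodic attractors, {\em Trans. Amer. Math. Soc.} 312 (1989).

\bibitem{ru} D. Ruelle,
Small random perturbations of dynamical systems and the definition of attractors,
{\em Comm. Math. Phys.} 82 (1981).

\bibitem{sgw} Y. Shi, S. Gan, L. Wen,
On the singular-hyperbolicity of star flows, {\em J. Mod. Dyn.} 8 (2014).

\bibitem{ta} F. Takens,
Heteroclinic attractors: time averages and moduli of topological conjugacy,
{\em Bol. Soc. Brasil. Mat.} 25 (1994).

\end{thebibliography}

\end{document}
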